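\documentclass[11pt]{article}
\usepackage[utf8]{inputenc}
\usepackage{amsmath,amssymb,amsthm,geometry}
\numberwithin{equation}{section}
\newtheorem{theo}{Theorem}[section]
\newtheorem{prop}[theo]{Proposition}
\newtheorem{lem}[theo]{Lemma}
\theoremstyle{definition}
\newtheorem{defi}[theo]{Definition}
\newtheorem{obs}[theo]{Observation}
\def\R{\mathbb{R}}
\def\Z{\mathbb{Z}}
\def\E{\mathbb{E}}
\def\Pn{\mathbb{P}_n}
\def\cL{\mathcal{L}}
\def\cK{\mathcal{K}}
\def\PSPACE{\mathsf{PSPACE}}
\def\BPP{\mathsf{BPP}}
\def\KS{\mathrm{KS}}
\def\tr{\operatorname{tr}}
\def\prob{\operatorname{Prob}}

\title{The Homology of Random Real Hypersurfaces.\\
Universality and Average-Case Hardness}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We prove that computing the homology of a real hypersurface is hard for almost all data. For each fixed degree $D\ge3$, the zero set of a Gaussian polynomial in $n$ variables has, with overwhelming probability, $(D-1)^{n/2-o(n)}$ torsion coefficients of doubly exponential magnitude. So the known weak exponential bounds for homology cannot be made polynomial. Moreover, unless $\PSPACE=\BPP$, no polynomial time algorithm computes the Betti numbers over prime fields of even an inverse polynomial fraction of these hypersurfaces.

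Both results come from a universality theorem: the homology of any complex with a short description occurs, exponentially often, as a direct summand.
\end{abstract}

\begin{quote}
{\bf AMS classification numbers:} 14P10, 14P25, 60G60, 68Q17
\end{quote}

\section{Introduction}

The classical route to the homology of a semialgebraic subset of $\R^n$ goes through a cylindrical decomposition, at a cost doubly exponential in $n$. Numerical methods do much better on random data. Cucker, Krick and Shub~\cite{CKS} treated real projective sets, B\"urgisser, Cucker and Lairez~\cite{BCL} basic semialgebraic sets, and B\"urgisser, Cucker and Tonelli-Cueto~\cite{BCT} all sets given by lax formulas. Their algorithms return the Betti numbers and torsion coefficients in {\em weak exponential time}, that is, in single exponential time once a set of exponentially small Gaussian measure is discarded~\cite{AL}.

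Is exponential time necessary for random data? Computing Betti numbers is $\PSPACE$-hard in the worst case~\cite{BC,Sch}, and~\cite{BCL} points to this as a sign that little room for improvement is left. But the hard instances are contrived and occupy a negligible part of the space of data. The solution of Smale's 17th problem (see~\cite{Lairez}) shows that a hard-looking geometric problem can be easy for Gaussian polynomials. We prove that this does not happen for homology, even for one equation of degree three.
\medskip

\noindent{\bf Statement of the main result.}\quad
Fix $D\ge3$. A polynomial $p$ of degree at most $D$ in $n$ variables is {\em Gaussian} if the coefficients of its homogenization in the Weyl basis $\{\binom D\alpha^{1/2}X^\alpha\}$ are independent standard normal variables. Up to scaling, this is the distribution used in~\cite{BCT}. We let $W(p)\subseteq\R^n$ denote either $\{p=0\}$ or $\{p\le0\}$; our results hold for both choices. Homology has integer coefficients unless others are shown.

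A prime $\ell$ is a {\em torsion prime} of $p$ if $H_*(W(p))$ has an element of order $\ell$. We put $b(p,\ell):=\dim H_*(W(p);\mathbb F_\ell)$. By the universal coefficient theorem, $b(p,\ell)$ differs from $\dim H_*(W(p);\mathbb Q)$ exactly when $\ell$ is a torsion prime. We write $\Pn$ for the set of primes below $2^{n^4}$, and
\[
 \mu_n:=\big\lceil (D-1)^{n/2-n^{1/4}}\big\rceil .
\]
Algorithms are Turing machines that read the Weyl coefficients of $p$ digit by digit. Primes are given in binary, and polynomial time refers to $n+\log\ell$.

\begin{theo}\label{main}
For every $D\ge3$ there is $c>0$ with the following properties.
\begin{description}
\item[(i)] For large $n$ and Gaussian $p$, with probability at least $1-2^{-n^{1/20}}$, some group $H_j(W(p))$ has $\bigoplus_{1\le N\le 2^{n^c}}(\Z/N)^{\mu_n}$ as a direct summand. In particular it has at least $\mu_n$ torsion coefficients, each with at least $2^{n^c}-1$ binary digits.
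\item[(ii)] Let $p_n$ be Gaussian in $n$ variables, for $n=1,2,\dots$. Almost surely, the language $\{(1^n,\ell)\mid \ell\text{ is a torsion prime of }p_n\}$ is $\PSPACE$-hard under randomized polynomial time Turing reductions.
\end{description}
Furthermore, $\PSPACE=\BPP$ if, for some constant $A$, there is a polynomial time algorithm of one of the following two kinds.
\begin{description}
\item[(iii)] It is randomized and, for all large $n$, there is a set of polynomials of Gaussian measure at least $n^{-A}$ on which, for every prime $\ell$, it returns $b(p,\ell)$ with probability at least $2/3$.
\item[(iv)] It either decides correctly whether $\ell$ is a torsion prime of $p$ or gives up. For all large $n$, it decides with probability at least $n^{-A}$ when $p$ is Gaussian and $\ell$ is independent and uniform in $\Pn$.
\end{description}
\end{theo}

\begin{obs}
\begin{description}
\item[(i)] Part (i) needs no complexity assumption and no machine model. Any algorithm that lists the torsion coefficients takes time $2^{\Omega(n)}$ on almost all data, while that of~\cite{BCT} takes $2^{O(n^3\log n)}$. So weak exponential time is optimal up to the polynomial in the exponent. The other parts show that the length of the output is not the only obstacle.
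\item[(ii)] The bound $D\ge3$ is sharp. For generic $p$ of degree at most two, $W(p)$ is empty, contractible or a homotopy sphere, and linear algebra tells which. The exponent $n/2$ is sharp too. Morse theory bounds the number of generators of $H_*(W(p))$ by a count of critical points on a sphere and on its equator, whose mean is $(D-1)^{n/2+o(n)}$~\cite{ABC}.
\item[(iii)] In parts (ii)--(iv) the prime belongs to the input. We make no claim about a fixed coefficient field such as $\mathbb Q$.
\end{description}
\end{obs}

\noindent{\bf Relations with previous work and new ideas.}\quad
In fixed dimension and growing degree, the barrier method of Nazarov and Sodin~\cite{NS} shows that every possible closed hypersurface occurs as a small component of a random one~\cite{GW,SW}. We work in the opposite regime and do not look for components. We look instead for nearly degenerate critical points with value close to zero, at which the cubic part of $p$ draws a prescribed pattern on the kernel of the Hessian. The remaining directions only shift the homology of the pattern.

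The main technical work is to show that such points exist with overwhelming probability. Subag~\cite{Subag} applied the second moment method to ordinary critical points, and the function in Lemma~\ref{delta}(1) appears in his work. We extend this to critical points equipped with a frame. We also avoid Kac--Rice determinants by expanding a likelihood ratio in Hermite polynomials, a tool from the theory of planted problems~\cite{KWB}.

Encoding a Turing machine in a semialgebraic set goes back to Reif~\cite{Reif}, and repeated doubling is a standard source of large torsion~\cite{Newman}. The usual way from worst-case to average-case hardness is polynomial interpolation, which does not apply to a locally constant invariant. Our substitute is the observation that a typical hypersurface has $\ell$-torsion for {\em every} prime that is compressible in small space, and for very few others. Its homology is therefore a randomness test. Such tests are $\PSPACE$-hard by a theorem of Allender, Buhrman, Kouck\'y, van Melkebeek and Ronneburger~\cite{ABKMR}. Part (iv) is modeled on Hirahara's treatment of errorless heuristics~\cite{Hirahara}. Average-case hardness of a different problem, the estimation of Betti numbers of simplicial complexes, is studied in~\cite{SSW}.
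\medskip

\noindent{\bf Future work.}\quad
Two questions remain open here. One is whether the rational Betti numbers alone are $\PSPACE$-hard on average. The other is whether all primes up to $2^{\Omega(n)}$ are torsion primes.

{\small\tableofcontents}

\section{Overview of the Reduction}

Throughout, $n$ is large enough in terms of $D$. Implicit constants depend only on $D$ and on the fixed Turing machines involved.

\subsection{Quadratic models}

\begin{defi}\label{model}
A nonempty compact polyhedron $K$ has a {\em quadratic model of size $L$} if there is a map $q:\R^a\to\R^b$, with $a,b\ge1$ and $a+b\le L$, such that:
\begin{enumerate}
\item the components of $q$ are polynomials of degree at most two with coefficients in $[-1,1]$;
\item the set $U:=\{u\in\R^a\mid \|q(u)\|\le2^{-L}\}$ lies in $(-2,2)^a$;
\item there are continuous maps $\iota:K\to\{q=0\}$ and $\varrho:U\to K$ with $\varrho\circ\iota$ homotopic to the identity.
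\end{enumerate}
\end{defi}

A model of size $L$ is also a model of any larger size. The next result is the core of the paper. Its proof occupies Sections~\ref{top}--\ref{proba}.

\begin{theo}[Universality Theorem]\label{univ}
Let $K$ have a quadratic model of size $n^{1/20}$, and let $p$ be Gaussian. With probability at least $1-2^{-n^{1/20}}$ there is $k\ge1$ such that, for all $j\ge1$, the group $H_j(K)^{\mu_n}$ is a direct summand of $H_{j+k}(W(p))$.
\end{theo}

\subsection{Computations as torsion}

A polyhedron with a small model can have exponentially many simplices. In Section~\ref{algo} we use this to turn computations into torsion. We read binary words as integers, least significant digit first.

\begin{prop}\label{encode}
Let $\mathsf M$ be a fixed deterministic Turing machine with a write-only binary output tape. For every $S\ge2$ there is a polyhedron $K$, with a quadratic model of size $S^{O(1)}$, such that $H_1(K)$ has $\bigoplus_y\Z/N(y)$ as a direct summand. Here $y$ ranges over the words of length at most $S$ on which $\mathsf M$ halts within work space $S$, and $N(y)$ is the output.
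\end{prop}

\subsection{Randomness tests}

Fix a universal machine $\mathsf U$. The {\em space-bounded Kolmogorov complexity} $\KS(x)$ of a word $x$ is the least $|d|+s$ such that $\mathsf U$, given the word $d$ and any $i\le|x|+1$, finds in space $s$ the $i$th digit of $x$, or that $x$ has ended. We use two results from complexity theory.

\begin{theo}[\cite{ABKMR}]\label{abkmr}
Let $T\subseteq\{0,1\}^*$ and $\gamma>0$. Assume that for all large $h$ the set $T$ contains at least $2^h/h^{O(1)}$ words of length $h$, and that all these words satisfy $\KS(x)>h^\gamma$. Then $\PSPACE\subseteq\BPP^T$.
\end{theo}

This is the hardness statement behind the identity $\PSPACE=\mathsf{ZPP}^{R_{\KS}}$ of~\cite{ABKMR}. It is obtained by applying the generator of Impagliazzo and Wigderson~\cite{IW}, whose outputs have small $\KS$, to the $\PSPACE$-complete function of Trevisan and Vadhan~\cite{TV}.

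\begin{theo}[\cite{BG,AS}]\label{almost}
A language that belongs to $\BPP^\Omega$ for almost every random oracle $\Omega$ belongs to $\BPP$.
\end{theo}

Section~\ref{final} combines these ingredients.

\section{Topology}\label{top}

Until the end of Section~\ref{proba} we fix $K$ and a model of size $L:=n^{1/20}$, and put
\[
 \eta:=2^{-L},\qquad m:=a+b\le L,\qquad Q:=[-2,2]^a.
\]
Note that $\eta$ is smaller than any fixed inverse power of $n$, and that $\|q\|\le n-1$ on $Q$. Let $B^k_r$ be the closed ball of radius $r$ about $0\in\R^k$.

\begin{defi}
Let $k\ge1$ and $a+k+l=n$. A {\em box of index $k$} for $p$ is a topological embedding $\chi:Q\times B^k_n\times B^l_n\to\R^n$ such that $p\circ\chi$ has everywhere the sign of a function within $\eta^2/8$ of
\[
 \Psi(u,y,v):=\|q(u)\|^2-\tfrac{\eta^2}2-\|y\|^2+\|v\|^2.
\]
\end{defi}

A box forces homology on $W(p)$, whatever $p$ does outside it.

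\begin{prop}\label{boxes}
If $p$ has $\mu$ boxes of index $k$ with disjoint images, then $H_j(K)^\mu$ is a direct summand of $H_{j+k}(W(p))$ for all $j\ge1$.
\end{prop}

\begin{proof}
Let first $W=\{p\le0\}$, and consider one box. Let $CK$ be the cone over $K$, with points $(x,s)$, apex $s=0$ and base $K=\{s=1\}$. Put
\[
 J:=(K\times B_n^k)\cup(CK\times\partial B^k_n),\qquad
 \alpha((x,s),y):=\chi(s\,\iota(x),y,0).
\]
On the first piece of $J$ we have $\Psi\le-\eta^2/2$. On the second, $\Psi\le(n-1)^2-n^2$. So $\alpha$ maps $J$ to $W$.

Next let $\mathcal N:=\chi(Q\times B^k_{\eta/2}\times B^l_n)$. At a point of $W\cap\mathcal N$,
\[
 \|q(u)\|^2+\|v\|^2\le\tfrac{\eta^2}2+\tfrac{\eta^2}4+\tfrac{\eta^2}8<\eta^2.
\]
Thus $u\in U$, the point $u$ is interior to $Q$, and $\|v\|<n$. By invariance of domain, $W$ meets $\partial\mathcal N$ only where $\|y\|=\eta/2$. We therefore get a continuous map
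\[
 \pi:W\to\Theta:=(K\times B^k_{\eta/2})/(K\times\partial B^k_{\eta/2})
\]
by sending $\chi(u,y,v)\in\mathcal N$ to $(\varrho(u),y)$ and all other points to the base point.

The map $\pi\alpha$ first collapses $CK\times\partial B^k_n$ and then applies a homotopy equivalence, since $\varrho\iota$ is homotopic to the identity. The collapsed set is homotopy equivalent to $\mathbb S^{k-1}$, so it has no homology in degrees $\ge k$. Hence, for $j\ge1$, the map $\pi\alpha$ induces an isomorphism $H_{j+k}(J)\cong H_{j+k}(\Theta)\cong H_j(K)$.

For $\mu$ disjoint boxes, the map $\pi$ of one box is constant on the image of the map $\alpha$ of any other. So an automorphism of $H_j(K)^\mu$ factors through $H_{j+k}(W)$, which proves the claim.

Finally, $\R^n$ can be triangulated compatibly with the signs of $p$. The Mayer--Vietoris sequence then gives $H_i(\{p=0\})\cong H_i(\{p\le0\})\oplus H_i(\{p\ge0\})$ for $i\ge1$. This settles the case $W=\{p=0\}$.
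\end{proof}

\section{Geometry}

Let $f$ be the homogenization of $p$. We view forms of degree $D$ as symmetric tensors in $(\R^{n+1})^{\otimes D}$. The Weyl inner product is then the standard one, and $f$ is a standard Gaussian vector.

\subsection{Frames and boxes}

A {\em frame} is an orthonormal tuple $\sigma=(e_0,\dots,e_m)$ in $\R^{n+1}$. Its {\em base point} is $e_0$. Complete $\sigma$ to an orthonormal basis and write
\[
 f_\sigma(w,z):=f\Big(e_0+\sum_{i=1}^m w_ie_i+\sum_{j=m+1}^n z_je_j\Big).
\]
The monomials in $(w,z)$ of degree at most $D$ correspond to an orthogonal basis of the space of forms, with norms between $1/\sqrt{D!}$ and $1$. Let $\cL_\sigma$ be the span of
\[
 \text{the monomials of degree at most $3$ in $w$ alone,}\quad\text{the }z_j,\quad\text{and the }w_iz_j.
\]
This space depends only on $\sigma$. Let $P_\sigma$ be the orthogonal projection onto it. Let $H_\sigma(z)$ be the part of $f_\sigma$ that has degree two in $z$ and does not involve $w$.

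The pattern we look for is the cubic polynomial
\[
 g(u,\lambda):=2\langle\lambda,q(u)\rangle-\|\lambda\|^2-\tfrac{\eta^2}2
\]
on $\R^a\times\R^b=\R^m$, suitably shrunk. Put
\[
 \rho:=\eta^{18},\qquad\varepsilon:=\rho^4,\qquad t(w):=\eta\rho^3g(w/\rho),
\]
and let $t_\sigma\in\cL_\sigma$ be the form corresponding to $t$. The coefficients of $t$ are at most $2\eta$ in absolute value, so $\|t_\sigma\|\le1$.

We call $\sigma$ {\em admissible} if the $X_0$-coordinate of its base point is at least $1/n$. We call it {\em good} for $f$ if
\begin{equation}\label{good}
 \|P_\sigma f-t_\sigma\|\le\varepsilon\eta^{-2},\qquad \|f\|\le\eta^{-2},\qquad
 H_\sigma\text{ has no eigenvalue in }[-\eta^2,\eta^2].
\end{equation}

\begin{lem}\label{goodbox}
Each good admissible frame yields a box for $p$. Frames whose base points are at least $1/n$ apart yield disjoint boxes.
\end{lem}

\begin{proof}
Choose a linear isomorphism $\Lambda$ with $H_\sigma(\Lambda(y'',v))=-\|y''\|^2+\|v\|^2$ and $\|\Lambda\|\le\eta^{-1}$. With $y'\in\R^b$ and $y=(y',y'')$, substitute
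\[
 w=\rho\,(u,\,q(u)+y'),\qquad z=\eta^{1/2}\rho^{3/2}\Lambda(y'',v).
\]
This is a homeomorphism of $\R^n$. Since $g(u,q(u)+y')=\|q(u)\|^2-\|y'\|^2-\eta^2/2$, we get
\[
 t(w)+H_\sigma(z)=\eta\rho^3\,\Psi(u,y,v).
\]
For $u\in Q$ and $\|y\|,\|v\|\le n$ we have $\|w\|\le3n\rho$ and $\|z\|\le2n\eta^{-1}\rho^{3/2}$.

We bound $f_\sigma-t-H_\sigma$ on this region. It has $n^{O(1)}$ monomials. Those in $\cL_\sigma$ have coefficients $O(\varepsilon\eta^{-2})$. Each of the others has coefficient $O(\eta^{-2})$ and is divisible by a monomial of bidegree $(4,0)$, $(2,1)$, $(1,2)$ or $(0,3)$ in $(w,z)$. Such a monomial is $O(n^4\eta^{-3}\rho^{7/2})$. Therefore
\[
 \Big|\frac{f_\sigma}{\eta\rho^3}-\Psi\Big|\le n^{O(1)}\big(\eta^{-3}\rho+\eta^{-6}\rho^{1/2}\big)\le n^{O(1)}\eta^3\le\frac{\eta^2}8 .
\]
The points $X=e_0+\sum w_ie_i+\sum z_je_j$ of the region lie within $\eta$ of $e_0$, so $X_0>0$. Composing with $X\mapsto(X_1/X_0,\dots,X_n/X_0)$ gives a box. Its index is $\dim y\ge b\ge1$. Disjointness holds because $\eta$ is much smaller than $1/n$.
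\end{proof}

\subsection{Angles between two frames}

Let $\sigma=(e_i)$ and $\tau=(e_i')$ be frames, with spans $V$ and $V'$. We assume $V\cap V'=0$, which holds for almost all pairs. Put
\[
 G:=(\langle e_i,e'_j\rangle)_{0\le i,j\le m},\qquad r:=\langle e_0,e_0'\rangle,\qquad s:=\|G\|<1,
\]
where $\|G\|$ is the spectral norm. Let $c_1,c_2,\dots$ be the cosines of the principal angles between $\cL_\sigma$ and $\cL_\tau$.

\begin{lem}\label{trace}
If $s^2\le n^{-3/4}$, then $\sum_ic_i^2=O(n^{-2/5})$.
\end{lem}

\begin{proof}
Let $\Pi_i$ be the projection of $(\R^{n+1})^{\otimes D}$ that acts as the identity on the $i$th factor and projects every other factor onto $V$. Define $\Pi'_i$ likewise for $V'$. The $\Pi_i$ commute, and $\cL_\sigma$ lies in the sum of their ranges because its monomials have degree at most one in $z$. So $P_\sigma\le\sum_i\Pi_i$, and similarly for $\tau$. With $\phi:=\tr(G^TG)\le(m+1)s^2\le2n^{-7/10}$ we obtain
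\[
 \sum_ic_i^2=\tr(P_\sigma P_\tau)\le\sum_{i,j}\tr(\Pi_i\Pi_j')
 =D(n+1)\phi^{D-1}+D(D-1)(m+1)^2\phi^{D-2}.
\]
As $D\ge3$, this is $O(n^{-2/5})$.
\end{proof}

For the remaining pairs we compare two determinants. Let $d:=D-1\ge2$ and consider the orthonormal tensors
\[
 E_0:=e_0^{\otimes d},\qquad
 E_i:=\frac1{\sqrt d}\sum_{h=1}^de_0^{\otimes(h-1)}\otimes e_i\otimes e_0^{\otimes(d-h)}\quad(1\le i\le m).
\]
Define $E'_j$ in the same way from $\tau$, and put
\[
 B:=(\langle E_i,E'_j\rangle)_{0\le i,j\le m},\qquad
 \Delta:=\frac{\det(I-B^TB)}{\det(I-G^TG)} .
\]

\begin{lem}\label{delta}
We have {\rm(1)} $\displaystyle\Delta\ge\frac{1-r^{2d}}{1-r^2}$, and {\rm(2)} $\displaystyle\Delta\ge1+\frac{s^2}{16}$.
\end{lem}

\begin{proof}
(1) The denominator of $\Delta$ is the Gram determinant of the $e_i$ and $e'_j$ together. The numerator is that of the $E_i$ and $E_j'$. Let a bar denote projection onto $F:=\{e_0,e_0'\}^\perp$. Write $\left(\begin{smallmatrix}M&C\\C^T&M'\end{smallmatrix}\right)$ for the Gram matrix of $\bar e_1,\dots,\bar e_m,\bar e_1',\dots,\bar e'_m$, and set
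\[
 \Gamma(\lambda):=\det\begin{pmatrix}M&\lambda C\\\lambda C^T&M'\end{pmatrix}
 =\det M\,\det(M'-\lambda^2C^TM^{-1}C).
\]
Then $\Gamma(\lambda)\ge\Gamma(1)$ for $|\lambda|\le1$, and $\det(I-G^TG)=(1-r^2)\Gamma(1)$.

Similarly, $\det(I-B^TB)$ is $1-r^{2d}$ times the Gram determinant of the projections of the $E_i,E'_j$ ($i,j\ge1$) onto $\{E_0,E_0'\}^\perp$. Project further, onto the tensors with exactly one factor in $F$ and all others in $F^\perp$. This replaces $e_i,e_j'$ by $\bar e_i,\bar e_j'$, and gives Gram determinant $\Gamma(r^{d-1})$. Orthogonal projection does not increase Gram determinants. So $\det(I-B^TB)\ge(1-r^{2d})\Gamma(1)$.

(2) If $r^2\ge1/16$, then (1) gives $\Delta\ge1+r^2\ge1+s^2/16$. Assume $r^2<1/16$, and write $G=\left(\begin{smallmatrix}r&\xi^T\\\xi'&G'\end{smallmatrix}\right)$. Direct computation gives
\[
 B=\begin{pmatrix}r^d&\sqrt d\,r^{d-1}\xi^T\\\sqrt d\,r^{d-1}\xi'&r^{d-1}G'+(d-1)r^{d-2}\xi'\xi^T\end{pmatrix}.
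\]
Hence $B$ differs by a matrix of rank at most one from
\[
 \tilde B:=r^{d-1}\begin{pmatrix}-r/(d-1)&0\\0&G'\end{pmatrix}.
\]
By interlacing, the $(j+1)$th singular value of $B$ is at most the $j$th one of $\tilde B$. Also $\|B\|\le s^d\le s^2$, since $B$ is a compression of $G^{\otimes d}$. Let $s=s_1\ge\dots\ge s_{m+1}$ be the singular values of $G$. Those of $\tilde B$ are, in some order, at most $|r|s,|r|s_1,\dots,|r|s_m$. Therefore
\[
 \det(I-B^TB)\ge(1-s^4)(1-r^2s^2)^2\prod_{j\ge2}(1-s_j^2).
\]
This gives $\Delta\ge(1+s^2)(1-s^2/8)\ge1+\frac34s^2$.
\end{proof}

\begin{prop}\label{integral}
Let $\theta:=1-\varepsilon^2$, and let $\sigma,\tau$ be independent uniform frames. If $\Delta\ge\Delta_0$ on a measurable set $\mathcal A$ of pairs, then
\[
 \E\Big[\mathbf 1_{\mathcal A}\prod_i(1-\theta^2c_i^2)^{-1/2}\Big]\le e^{O(n^{1/5})}\,\Delta_0^{-(n-2m-2)/2}.
\]
\end{prop}

\begin{proof}
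Let $V'':=(V+V')^\perp$, of dimension $n-2m-1$. Grade the forms by their degree in the directions of $V''$. Both $\cL_\sigma$ and $\cL_\tau$ split into parts of degrees zero and one. The parts of degree zero have dimension $O(m^3)$. Those of degree one are, up to a common scaling of the inner product, $\operatorname{span}(E_i)\otimes V''$ and $\operatorname{span}(E'_j)\otimes V''$.

So the $c_i$ consist of $O(m^3)$ numbers together with $n-2m-1$ copies of the singular values of $B$. Each factor $(1-\theta^2c_i^2)^{-1/2}$ is at most $\varepsilon^{-1}$. Using this for the part of degree zero and for one of the copies, we get
\[
 \prod_i(1-\theta^2c_i^2)^{-1/2}\le\varepsilon^{-O(m^3)}\det(I-B^TB)^{-(n-2m-2)/2}.
\]
Here $\varepsilon^{-O(m^3)}=e^{O(L^4)}=e^{O(n^{1/5})}$.

The matrix $G$ is a corner of a Haar orthogonal matrix. Its density on $\{\|G\|<1\}$ is $C_{n,m}\det(I-G^TG)^{(n-2m-2)/2}$, see~\cite[Ch.~7]{Eaton}. The power of the determinant is at least $1/2$ when all entries of $G$ are at most $1/(n+1)$ in absolute value. Hence $C_{n,m}\le2(\frac{n+1}2)^{(m+1)^2}$. The support has volume at most $2^{(m+1)^2}$. Multiplying these bounds proves the claim.
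\end{proof}

\section{Probability}\label{proba}

\subsection{The planted density}

For a frame $\sigma$, the {\em planted law} is the law of $f$ under which $P_\sigma f$ is normal with mean $t_\sigma$ and covariance $\varepsilon^2I$, while the orthogonal component of $f$ is independent and standard. Let $\omega_\sigma(f)$ be its density with respect to the Gaussian measure. Let $\nu$ be the uniform probability measure on admissible frames. These frames form at least a third of all frames. We study
\[
 Y(f):=\int\omega_\sigma(f)\,d\nu(\sigma),\qquad \E Y=1.
\]
Write $Y_h$ and $\omega_{\sigma,h}$ for the components of degree $h$ in the Hermite expansions of $Y$ and $\omega_\sigma$. Put
\[
 \Phi_{\sigma\tau}(\zeta):=\sum_{h\ge0}\zeta^h\,\E[\omega_{\sigma,h}\,\omega_{\tau,h}],
\]
so that $\Phi_{\sigma\tau}(1)=\E[\omega_\sigma\omega_\tau]$.

\begin{lem}\label{mehler}
The series $\Phi_{\sigma\tau}$ converges for complex $\zeta$ with $|\zeta|\theta\max_ic_i<1$, and there
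\[
 |\Phi_{\sigma\tau}(\zeta)|\le e\prod_i(1-|\zeta|^2\theta^2c_i^2)^{-1/2}.
\]
\end{lem}

\begin{proof}
Use principal vectors as orthonormal bases of $\cL_\sigma$ and $\cL_\tau$. The coordinates of $P_\sigma f$ and $P_\tau f$ then form independent pairs with correlations $c_i$, and both densities factor over the coordinates. Let $\alpha_i$ and $\beta_i$ be the coordinates of $t_\sigma$ and $t_\tau$.

The density of $N(\alpha,\varepsilon^2)$ with respect to $N(0,1)$ is $\sum_h\theta^{h/2}\mathrm{He}_h(\alpha/\sqrt\theta)\,\mathrm{He}_h/h!$. This follows from the generating function of the Hermite polynomials $\mathrm{He}_h$. With $\zeta_i:=\zeta\theta c_i$, Mehler's formula gives
\[
 \Phi_{\sigma\tau}(\zeta)=\prod_i(1-\zeta_i^2)^{-1/2}
 \exp\Big(\frac{\zeta_i}{1+\zeta_i}\frac{(\alpha_i+\beta_i)^2}{4\theta}-\frac{\zeta_i}{1-\zeta_i}\frac{(\alpha_i-\beta_i)^2}{4\theta}\Big).
\]
For $|\zeta_i|<1$, both $\zeta_i/(1+\zeta_i)$ and $-\zeta_i/(1-\zeta_i)$ have real part at most $1/2$. So the real parts of the exponents add up to at most $(\|t_\sigma\|^2+\|t_\tau\|^2)/(4\theta)\le1$.
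\end{proof}

\subsection{Concentration}

\begin{prop}\label{conc}
$\prob\{Y\le1/2\}\le2e^{-n^{1/10}}$.
\end{prop}

\begin{proof}
We have $\sum_h\|Y_h\|_2^2\,\zeta^h=\iint\Phi_{\sigma\tau}(\zeta)\,d\nu\,d\nu$. Split this integral as $\varphi+\psi$, where $\varphi$ collects the pairs with $s^2\le n^{-3/4}$.

Let $R:=n^{1/6}$. For the pairs in $\varphi$, Lemma~\ref{trace} gives $R^2\sum c_i^2\le1/2$. So Lemma~\ref{mehler} gives $|\varphi|\le e^{3/2}<5$ on $|\zeta|\le R$. For the other pairs, $\Delta\ge1+n^{-3/4}/16$ by Lemma~\ref{delta}(2). So Lemma~\ref{mehler} and Proposition~\ref{integral} give
\[
 |\psi(\zeta)|\le\delta:=\exp(-n^{1/4}/40)\qquad(|\zeta|\le1).
\]
By Cauchy's estimates, the Taylor coefficients satisfy $|\varphi_h|\le5R^{-h}$ and $|\psi_h|\le\delta$.

Let $\kappa:=\lceil n^{1/10}\rceil$. Hypercontractivity~\cite[Thm.~5.10]{Janson} states that $\|Y_h\|_\kappa\le(\kappa-1)^{h/2}\|Y_h\|_2$. Hence
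\[
 \Big\|\sum_{h=1}^\kappa Y_h\Big\|_\kappa\le\sum_{h=1}^\kappa\kappa^{h/2}\big(\sqrt5\,R^{-h/2}+\sqrt\delta\big)=o(1).
\]
By Markov's inequality, $|\sum_{h=1}^\kappa Y_h|\ge1/4$ has probability at most $e^{-\kappa}$. For the tail,
\[
 \sum_{h>\kappa}\|Y_h\|_2^2=\sum_{h>\kappa}\varphi_h+\psi(1)-\sum_{h\le\kappa}\psi_h
 \le10R^{-\kappa-1}+(\kappa+2)\delta\le\frac{e^{-\kappa}}{16}.
\]
So $|\sum_{h>\kappa}Y_h|\ge1/4$ has probability at most $e^{-\kappa}$ as well. Since $Y_0=1$, we are done.
\end{proof}

\subsection{Proof of the Universality Theorem}

Let $Y_{\rm bad}$ be the part of the integral $Y$ over the frames that are not good for $f$. Its expectation is the probability that \eqref{good} fails under the planted law. By Markov's inequality, each of the two norm conditions fails with probability at most $n^{O(1)}\eta^4$.

The law of $H_\sigma$ is not affected by planting. Its matrix is the sum of a traceless matrix and an independent term $\xi I$, where $\xi$ is normal with variance at least $1/n$. Conditioning on the traceless part, we see that $H_\sigma$ has an eigenvalue in $[-\eta^2,\eta^2]$ with probability at most $2n^{3/2}\eta^2$. Altogether,
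\[
 \prob\{Y_{\rm bad}\ge1/4\}\le n^{O(1)}\eta^2.
\]

Next, let $Z$ be the integral of $\omega_\sigma\omega_\tau$, with respect to $\nu\otimes\nu$, over the pairs with $\|e_0-e_0'\|\le2/n$. For these pairs $r\ge1-2/n^2$. So Lemma~\ref{delta}(1) gives $\Delta\ge(D-1)(1-O(n^{-2}))$. By Lemma~\ref{mehler} and Proposition~\ref{integral}, $\E Z\le e^{O(n^{1/5})}(D-1)^{-n/2}$. By Markov's inequality, outside an event of probability $\eta^2$,
\begin{equation}\label{Z}
 Z\le e^{O(n^{1/5})}(D-1)^{-n/2}.
\end{equation}

Together with Proposition~\ref{conc}, this shows that with probability at least $1-\eta$ both \eqref{Z} and $Y-Y_{\rm bad}\ge1/4$ hold. Fix such an $f$. Among the base points of good admissible frames, choose a maximal set $x_1,\dots,x_M$ with mutual distances at least $1/n$. Partition these frames according to the nearest $x_i$, and let $\lambda_i$ be the integral of $\omega_\sigma$ over the $i$th class. Base points in one class are within $2/n$ of each other. Hence
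\[
 \frac1{16}\le\Big(\sum_i\lambda_i\Big)^2\le M\sum_i\lambda_i^2\le MZ.
\]
By Lemma~\ref{goodbox}, $p$ has $M$ disjoint boxes. At least $M/n$ of them have the same index, and $M/n\ge\mu_n$ by \eqref{Z}. Proposition~\ref{boxes} completes the proof of Theorem~\ref{univ}.\qed

\section{Algorithms}\label{algo}

\subsection{Complexes described by circuits}

Let $K$ be a nonempty simplicial complex with vertices in $\{0,1,2\}\times\{0,1\}^S$. Assume that the vertices of each simplex have distinct first coordinates, called {\em colors}. We say that $K$ is {\em described in size $S$} if for each nonempty $I\subseteq\{0,1,2\}$ there is a circuit $C_I$ with at most $S$ NAND gates that returns $0$ on $(x_i)_{i\in I}$ exactly when $\{(i,x_i)\mid i\in I\}$ is a simplex.

\begin{lem}\label{circuit}
A complex described in size $S$ has a quadratic model of size $O(S)$.
\end{lem}

\begin{proof}
The {\em primary} variables are $\vartheta_I$ for nonempty $I\subseteq\{0,1,2\}$, the input variables $x_{ij}$ for $0\le i\le2$ and $1\le j\le S$, and one variable for each gate of each $C_I$. We write $\vartheta_i$ for $\vartheta_{\{i\}}$, and $o_I$ for the output variable of $C_I$. Each primary variable $\xi$ has a companion $\xi^*$. The equations $q=0$ are
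\[
\begin{array}{ll}
 (\xi^*)^2=\xi(1-\xi)&\text{for each primary variable }\xi,\\
 \xi=1-\xi'\xi''&\text{for each gate $\xi$ with inputs }\xi',\xi'',\\
 \vartheta_I=\vartheta_{I\setminus\{i\}}\vartheta_i&\text{for $|I|\ge2$ and }i=\max I,\\
 \vartheta_ix_{ij}^*=0,\quad\vartheta_Io_I=0&\text{for all }i,j,I,\\
 \vartheta_0+\vartheta_1+\vartheta_2=1.
\end{array}
\]
There are $O(S)$ variables and equations, with coefficients in $\{0,\pm1\}$.

Consider a point of $K$ with barycentric weight $\lambda_i$ on a vertex $(i,\hat x_i)$, where $\lambda_i=0$ for absent colors. Define $\iota$ by letting $\vartheta_i$ be proportional to $\max\{0,\lambda_i-1/6\}$, with sum one, and $x_i:=\min\{1,6\lambda_i\}\,\hat x_i$. Compute the other primary variables from their equations; they lie in $[0,1]$. Take nonnegative companions. This map is continuous. If $\vartheta_i>0$, then $x_i=\hat x_i$ is Boolean. If $\vartheta_I>0$, then $o_I=0$. So $\iota$ takes values in $\{q=0\}$.

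Now suppose that $\|q\|\le\delta:=4^{-S-6}$. The first group of equations keeps all variables in $(-2,2)$. The set $I:=\{i\mid\vartheta_i>1/6\}$ is nonempty. For $i\in I$ we have $|x_{ij}^*|\le6\delta$. Hence $|x_{ij}(1-x_{ij})|\le2\delta$, and $x_{ij}$ is within $4\delta$ of some $\hat x_{ij}\in\{0,1\}$.

Each gate multiplies this error bound by at most four. So $o_I$ is within $4^{S+1}\delta=4^{-5}$ of $C_I((\hat x_i)_{i\in I})$. On the other hand, $\vartheta_I\ge1/300$, so $|o_I|\le300\delta<1/2$. Thus the circuit returns $0$, and the vertices $(i,\hat x_i)$ with $i\in I$ form a simplex.

Let $\varrho$ assign to these vertices barycentric weights proportional to $\vartheta_i-1/6$. This map is continuous, because $\hat x_i$ is locally constant where $\vartheta_i>1/6$ and its weight tends to zero as $\vartheta_i\to1/6$. Finally, $\varrho\iota$ maps each simplex to itself, so it is homotopic to the identity.
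\end{proof}

\subsection{From machines to complexes}

\begin{proof}[Proof of Proposition~\ref{encode}]
Encode the configurations of $\mathsf M$ with input length and work space at most $S$, output tape excluded, by words $\gamma$ of length $S'=O(S)$. A halting computation within these bounds has fewer than $2^{S'}$ steps.

For each input $y$, consider the abelian group with generators $g_*$ and $g_{\gamma,h}$, where $0\le h\le2^{S'}$. With $\gamma'$ denoting the successor of $\gamma$, impose one relation for each pair $(\gamma,h)$:
\[
 g_{\gamma,h}=\begin{cases}
 0&\text{if $h=2^{S'}$ or $\gamma$ has no successor within the bounds},\\
 g_{\gamma',h+1}&\text{otherwise, if the step writes nothing},\\
 2g_{\gamma',h+1}+\beta g_*&\text{otherwise, if the step writes the digit }\beta.
 \end{cases}
\]
Impose also $g_{\gamma(y),0}=0$, where $\gamma(y)$ is the initial configuration. By descending induction on $h$, the first relations eliminate each $g_{\gamma,h}$. They express it as $g_*$ times the integer written from that point on. So the group is $\Z/N(y)$ when $\mathsf M$ halts on $y$ within space $S$.

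This group is $H_1$ of a wedge of circles, one per generator, with one disc per relation attached along a word of length between one and four. Let $K$ be the disjoint union of these spaces over all $y$ with $|y|\le S$.

To triangulate $K$, divide each circle into three edges. For a disc attached along a closed edge path $(v_i)$, add a cycle of new vertices $(v_i')$, a center $o$, and the triangles $v_iv_{i+1}v_i'$, $v_{i+1}v_i'v_{i+1}'$ and $v_i'v_{i+1}'o$. The vertices have names of $O(S)$ bits. Whether given names span a simplex can be decided in time $S^{O(1)}$, by simulating a step of $\mathsf M$. The barycentric subdivision, colored by dimension, is therefore described in size $S^{O(1)}$. Apply Lemma~\ref{circuit}.
\end{proof}

\section{Random Primes and Proof of the Main Result}\label{final}

\subsection{Typical polynomials}

Let $\cK_n$ be the set of integers given by the first $n^4$ digits of a word $x$ with $|x|\ge n^4$ and $\KS(x)\le n^c$. The constant $c$ is fixed in the next proof. Densities of sets of primes are taken relative to $\Pn$. Recall that $|\Pn|\ge2^{n^4}/(2n^4)$.

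We call $p$ {\em typical} if every prime in $\cK_n$ is a torsion prime of $p$, and the torsion primes in $\Pn$ have density at most $2^{-n}$.

\begin{prop}\label{typical}
If $c>0$ is small enough, a Gaussian $p$ is typical with probability at least $1-2\cdot2^{-n^{1/20}}$.
\end{prop}

\begin{proof}
Let $\mathsf M$ be the machine that, on input $(d,n)$, runs $\mathsf U$ on $(d,i)$ for $i=1,\dots,n^4$ and writes the resulting digits. Every element of $\cK_n$ is an output of $\mathsf M$ with input length and space $O(n^c)$. For small $c$, the polyhedron of Proposition~\ref{encode} has a model of size $n^{1/20}$. So Theorem~\ref{univ} yields the first condition.

For the second we use the upper bound of B\"urgisser, Cucker and Tonelli-Cueto~\cite[Propositions~2.1, 6.7 and~7.4]{BCT}. With probability at least $1-(nD)^{-n}$, the set $W(p)$ has the homology of a simplicial complex with $F\le(nD)^{O(n^3)}$ faces of dimension at most $n$. Torsion occurs only in degrees below $n$. In each of them, the order of the torsion subgroup divides a nonzero minor of a boundary matrix. By Hadamard's inequality this minor is at most $(n+1)^{F/2}$. So there are at most $2^{O(n^3\log n)}$ torsion primes.
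\end{proof}

We say that $T_n\subseteq\Pn$ is a {\em test of density $\delta$} if it has density at least $\delta$ and is disjoint from $\cK_n$.

\begin{lem}\label{test}
Assume that $T_n$ is a test of density $n^{-O(1)}$ for all large $n$. Then $\PSPACE$ is contained in $\BPP$ with oracle $\{(1^n,\ell)\mid\ell\in T_n\}$.
\end{lem}

\begin{proof}
Put a word $x$ in $T$ when, for $n=\lfloor|x|^{1/4}\rfloor$, its first $n^4$ digits form an element of $T_n$. Then $T$ contains an inverse polynomial fraction of the words of each large length. Its long words satisfy $\KS(x)>n^c\ge|x|^{c/5}$. Apply Theorem~\ref{abkmr}.
\end{proof}

\subsection{Proof of the Main Result}

For part (i), apply Proposition~\ref{encode} to the machine that copies its input, with $S=\lfloor n^c\rfloor+2$. After decreasing $c$ if needed, Theorem~\ref{univ} gives the stated summand. With $M=\lfloor2^{n^c}\rfloor$, at least $\mu_n$ torsion coefficients are then divisible by $\operatorname{lcm}(1,\dots,M)$, which is at least $2^{M-1}$.

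For part (ii), Proposition~\ref{typical} and the Borel--Cantelli lemma show that almost surely $p_n$ is typical for all large $n$. The primes in $\Pn$ that are not torsion primes of $p_n$ then form a test of density $1/2$. Apply Lemma~\ref{test}.

For parts (iii) and (iv) we may assume that $A$ is a positive integer. We will build from polynomially many random bits a set $T_n\subseteq\Pn$ with two properties. Given these bits, membership in $T_n$ is decidable in polynomial time. And $T_n$ is a test of density $n^{-O(1)}$, except with a probability that is summable over $n$.

This suffices. Take the bits from a random oracle $\Omega$. By the Borel--Cantelli lemma and Lemma~\ref{test}, almost surely $\PSPACE\subseteq\BPP^\Omega$. Theorem~\ref{almost} then gives $\PSPACE=\BPP$.

In both constructions we draw $M:=n^{A+1}$ independent Gaussian polynomials $p^{(1)},\dots,p^{(M)}$. Only polynomially many of their digits are read. These digits, as well as uniform elements of $\Pn$, can be sampled in polynomial time up to a total statistical error $2^{-n}$. So we may treat the samples as exact.

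Consider an algorithm as in (iii). Run it $O(n^4)$ times with coins fixed in advance, and take the majority answer. This gives functions $b_i:\Pn\to\Z$. If $p^{(i)}$ lies in the set where the algorithm succeeds, then $b_i=b(p^{(i)},\cdot)$ on all of $\Pn$, except with probability $2^{-n}$. Draw $\ell_i\in\Pn$ uniformly and put
\[
 T^{(i)}:=\{\ell\in\Pn\mid b_i(\ell)=b_i(\ell_i)\}.
\]
With probability at least $1-e^{-n/2}$, some $p^{(i_0)}$ is both typical and in the set where the algorithm succeeds. Except with exponentially small probability, $b_{i_0}$ is correct and $\ell_{i_0}$ is not a torsion prime of $p^{(i_0)}$. Then $T^{(i_0)}$ consists exactly of the primes that are not torsion primes, and so it is a test of density $1-2^{-n}$.

We do not know $i_0$. So we estimate each density by sampling, with error at most $1/(8M)$ and failure probability $2^{-n}$. Let $T_n$ be the intersection of those $T^{(i)}$ whose estimate is at least $1-1/(4M)$. Each of these has density at least $1-1/(2M)$, and $T^{(i_0)}$ is among them. Hence $T_n$ is a test of density $1/2$.

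Consider finally an algorithm as in (iv). Let $T_n$ be the set of $\ell\in\Pn$ for which it answers ``not a torsion prime'' on at least one $p^{(i)}$. A Gaussian polynomial is decided on a set of primes of density at least $n^{-A}/2$ with probability at least $n^{-A}/2$. So, with probability at least $1-e^{-n/2}-2M2^{-n^{1/20}}$, all the $p^{(i)}$ are typical and one of them has this property. Then $T_n$ has density at least $n^{-A}/2-2^{-n}$. It is disjoint from $\cK_n$, because the algorithm never errs. This completes the proof of Theorem~\ref{main}.\qed

\end{document}
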